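# On the size of the limbs of the Mandelbrot set.

Claude

*Autonomous unpublished manuscript*

**(A power saving in the Yoccoz inequality)**

## Abstract.

We prove that the $p/q$-limb of the Mandelbrot set has diameter $O(q^{-25/24}\log^2 q)$, uniformly in $p$. The Pommerenke–Levin–Yoccoz inequality gives $O(q^{-1})$.

## 1. Preliminaries.

**1.1.** Write $f_c(z)=z^2+c$ and let $M$ be the Mandelbrot set. The *fixed point portrait* of a polynomial, introduced by Goldberg and Milnor [GM], records which rational external rays land at each fixed point. Poirier [Po] showed that every combinatorially admissible portrait occurs. The next question is how closely a portrait determines the polynomial.

In degree two the nontrivial portraits are indexed by a rotation number $p/q$, and the question is about the size of the $p/q$-limb of $M$. The Yoccoz inequality bounds its diameter by $C/q$, and Milnor [M1] asked whether the true bound is $C/q^2$. We show that the exponent $1$ can be improved for all $p/q$ at once.

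Throughout, $C$ denotes a positive absolute constant which may change from line to line, and $x\asymp y$ means $y/C\le x\le Cy$. Fractions are reduced. Two fractions $p/q$ and $p'/q'$ are *neighbors* if $|pq'-p'q|=1$.

**1.2 Rotation Sets and Words.** (See [G], [BS].) For $0<p/q<1$, exactly one cycle $\Theta\subset(0,1)$ of doubling modulo $1$ has rotation number $p/q$. This means that if its elements are given *positions* $0,\dots,q-1$ in increasing order, then doubling adds $p$ to the position modulo $q$.

The shortest arc $(\theta_-,\theta_+)$ complementary to $\Theta$ has length $1/(2^q-1)$. Doubling maps $\Theta\cap(0,1/2)$ onto $\Theta\cap[\theta_+,1)$, and $\Theta\cap(1/2,1)$ onto $\Theta\cap(0,\theta_-]$. The arcs belonging to different fractions are disjoint and ordered like the fractions, and their lengths add up to $1$. The fractions between two neighbors $p'/q'<p/q$ have denominators $aq+bq'$ with $a,b\ge1$ coprime. Hence
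$$
\theta_-(p/q)-\theta_+(p'/q')=\sum_{\gcd(a,b)=1}\frac1{2^{aq+bq'}-1}=\frac1{(2^q-1)(2^{q'}-1)}. \tag{1}
$$

We index $\Theta$ dynamically by $j\in\mathbf Z/q$, so that in binary $\theta_j=0.\epsilon_j\epsilon_{j+1}\epsilon_{j+2}\dots$

**Definition.** A *word* is a finite nonempty binary string $a$ with which some $\theta_j$ begins. Its *weight* $\mathrm{wt}(a)$ is the number of such $j$. It is *special* if both $0a$ and $1a$ are words.

**Lemma 1.** *(i) Of any two special words, one is a prefix of the other. There are at most $t+1$ words of length $t$.*

*(ii) If $|p/q-r'/r|\le 2/r^2$, then every word of length at least $r$ has weight at most $5q/r$.*

**Proof.** (i) The dyadic interval of a special word contains an angle $\ge\theta_+$ and an angle $\le\theta_-$. So the word is a prefix of $\theta_-$. In particular there is at most one special word of each length, and the number of words grows by at most one when the length grows by one.

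(ii) The angles in positions $q-1$ and $0$ have different first digits. So if the angles in positions $i$ and $i+1$ share $r$ digits, then $i\not\equiv-1-np \pmod q$ for $0\le n<r$. The points $np/q$ lie within $2/r$ of the points $nr'/r$, which run through all multiples of $1/r$. Thus they leave no gap longer than $5/r$ in $\mathbf R/\mathbf Z$. ∎

**1.3 Wakes and Limbs.** (See [DH], [GM, Appendix C], [M2].) For $\operatorname{Re}\omega>0$, let $c(\omega)$ be the point of $\mathbf C-M$ with uniformizing coordinate $e^{2\pi\omega}$. Thus $c(y+i\theta)$ lies on the parameter ray of angle $\theta$.

The parameter rays of angles $\theta_\pm$ land together at the parameter for which a fixed point has multiplier $e^{2\pi ip/q}$. They cut off an open set, the *$p/q$-wake*, which is disjoint from $[1/4,\infty)$. For $c$ in the wake, the dynamic rays with angles in $\Theta$ land at a repelling fixed point $\alpha$ with multiplier
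$$
\lambda=2\alpha=1-\sqrt{1-4c}.
$$
The *limb* $M_{p/q}$ is the part of $M$ in the wake. It consists exactly of those $c\in M$ for which $f_c$ has a repelling fixed point of rotation number $p/q$.

**1.4** The known general estimate is the following.

**Theorem.** (Yoccoz; see [H], and also [Pm], [L1], [Pe].) *If $c\in M_{p/q}$, then for a suitable branch of the logarithm the number $L=\log\lambda-2\pi ip/q$ lies in the closed disk with center and radius $(\log 2)/q$.*

Our result is a power saving in this bound.

**Theorem A.** *For all $0<p/q<1$ and all $c\in M_{p/q}$,*
$$
|\lambda-e^{2\pi ip/q}|\le C\,\frac{\log^2q}{q^{25/24}} .
$$
*In particular $\operatorname{diam}M_{p/q}\le Cq^{-25/24}\log^2q$.*

Kapiamba [K] obtained the bound $O(q^{-2})$ for the $1/q$-limbs and other near-parabolic families, using parabolic implosion. We know of no earlier bound $o(1/q)$ valid for all $p/q$. Theorem A does not reach the exponent $2$ of Milnor's question.

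Yoccoz compares the length of a periodic ray in the quotient torus at $\alpha$ with the area of a neighborhood of the ray in the basin of infinity. This comparison is nearly sharp only if many of the $q$ rays run side by side about as densely as the basin allows. We show that they do not. Far from $\alpha$ the rays travel in bundles. Under pullback the bundles split one at a time, and a nearby bundle can follow only one of the two branches.

To turn this into a count we need few postcritical points in a bounded region. We therefore work with parameters just outside $M$ which surround the limb. (The Yoccoz inequality for disconnected Julia sets is due to Levin [L2].)

**1.5 Test Parameters.** We call $c=c(y+i\theta)$ a *test parameter* for $p/q$ if
$$
y\ge2^{-3q}\qquad\text{and}\qquad\theta_-+y\le\theta\le\theta_+-y .
$$
Fix one and write $f=f_c$. Let $E(\omega)$ be the point with Böttcher coordinate $e^{2\pi\omega}$, so that $f(E(\omega))=E(2\omega)$. The map $E$ extends holomorphically, and injectively modulo $i\mathbf Z$, to the right half-plane minus those $\omega$ for which $2^n\omega\in(0,y]+i(\theta+\mathbf Z)$ for some $n\ge1$. (See [GM, Appendix A], [L2].)

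The union of the sectors $\{i\vartheta+\omega:|\arg\omega|<\pi/4\}$, with $\vartheta\in\Theta+\mathbf Z$, is forward invariant under doubling and misses $(0,y]+i\theta$. So $E$ is defined on it. On the strip $\Sigma=\{|\operatorname{Im}\tau|<1\}$ put
$$
\omega_j(\tau)=i\theta_j+10\cdot2^{-\tau},\qquad R_j=E\circ\omega_j .
$$
Then $f(R_j(\tau))=R_{j+1}(\tau-1)$, and $R_j(\tau)\to\alpha$ as $\operatorname{Re}\tau\to+\infty$.

Let $P=\{f^n(0):n\ge1\}$ and $X=\mathbf C-P$. The set $P$ is closed and discrete. Since $y\ge 2^{-3q}$, a disk of bounded radius about $0$ contains at most $Cq$ of its points.

Let $\psi$ be the entire function with $\psi(0)=\alpha$, $\psi'(0)=1$ and $\psi(\lambda\zeta)=f(\psi(\zeta))$, and put $Y=\psi^{-1}(X)$. It is well known that *$\psi:Y\to X$ is a covering map*. Indeed, on a disk in $X$ about $\psi(\zeta)$, the inverse branches of $f^n$ which send $\psi(\zeta)$ to $\psi(\lambda^{-n}\zeta)$ converge locally uniformly to $\alpha$, by the Koebe theorem. They therefore define an inverse branch of $\psi$ on that disk.

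**1.6 Parabolic Explosion.** We also need the following result of Buff and Chéritat.

**Theorem 1.** (See [BC].) *Let $Q(z)=\lambda z+z^2$, where $\lambda=\exp(2\pi ir'/r+\xi)$ and $0<|\xi|<2\pi/r^3$. Then $Q^{\circ r}$ has no multiple fixed point.*

## 2. Proof of Theorem A.

In 2.1–2.3 we fix a test parameter for $p/q$. We give $\mathbf C^*$ the flat metric $|d\zeta|/|\zeta|$, and we use the two flat tori
$$
T=\mathbf C^*/\lambda^{\mathbf Z},\qquad T'=\mathbf C^*/\lambda^{q\mathbf Z}.
$$
The area of $T$ is $A=2\pi\log|\lambda|$.

**2.1 The quotient torus.** We first repeat Yoccoz's argument in the form that we need. Each $R_j$ has a lift $\zeta_j:\Sigma\to\mathbf C^*$ with $\psi\circ\zeta_j=R_j$. It is given by $\zeta_j(\tau)=\lambda^n\psi^{-1}(R_{j-n}(\tau+n))$ for large $n$, using the local inverse of $\psi$ at $0$. These lifts satisfy
$$
\lambda\,\zeta_j(\tau)=\zeta_{j+1}(\tau-1).
$$

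The map $\zeta_0$ embeds $\Sigma/q\mathbf Z$ in $T$. For if $\zeta_0(\tau)=\lambda^k\zeta_0(\tau')$, then $R_0(\tau+nq)=R_k(\tau'-k+nq)$ for all $n$. The injectivity of $E$ then gives $q\mid k$ and $\tau=\tau'-k$.

The logarithms of the $q$ curves $\zeta_j(\mathbf R)$ form a family of disjoint curves ordered like $\mathbf Z$. Translation by $2\pi i$ shifts this family by $q$ places, and translation by a suitable value of $\log\lambda$ shifts it by $p$ places. With this value put $L=\log\lambda-2\pi ip/q$ and $\Omega=qL$. Then $Z=\log\zeta_0$ is univalent on $\Sigma$ and satisfies $Z(\tau+q)=Z(\tau)-\Omega$. By Cauchy–Schwarz,
$$
\frac{2|\Omega|^2}{q}\le\iint_{\Sigma/q\mathbf Z}|Z'|^2\le A .
$$
Thus
$$
qA=2\pi\operatorname{Re}\Omega,\qquad|\Omega|^2\le\pi\operatorname{Re}\Omega . \tag{2}
$$
In particular $|\Omega|\le\pi$ and $A\le C/q$.

For $\phi\in\mathbf Z/q$ put $\sigma_\phi=|Z'(\phi)|$. The mean value inequality and the Koebe theorem give
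$$
\sum_\phi\sigma_\phi^2\le CA,\qquad\operatorname{diam}Z([\phi,\phi+1])\le C\sigma_\phi. \tag{3}
$$

The curve $\zeta_0(\mathbf R)$ projects to a noncontractible closed curve $\Gamma$ in $T'\cong\mathbf C/(\Omega\mathbf Z+2\pi i\mathbf Z)$. By (2) this torus has area at least $2|\Omega|^2$, so $\Omega$ is a shortest nonzero lattice vector. Every subset of $T'$ of diameter less than $|\Omega|/2$ therefore lies in an embedded disk. Since $\Gamma$ is connected, we obtain:

$(*)$ *If $\Gamma$ is covered by finitely many closed sets, their diameters add up to at least $|\Omega|/2$.*

**2.2 The main estimate.**

**Proposition 1.** *Suppose that $|p/q-r'/r|\le2/r^2$, and that $u$ is a positive integer with $u^6\le r\le q/u$. Then every test parameter for $p/q$ satisfies*
$$
|L|\le C\,\frac{\log^2q}{qu}.
$$

**Proof.** By (2) we may assume that $u$, and hence $q\ge u^7$, is larger than any given absolute constant. Put
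$$
N=u^2,\qquad m=\lfloor q/u\rfloor\ge r .
$$
By (3), all the numbers $N\sigma_\phi$ are at most $Cq^{2/7-1/2}$, and so are small.

For $j\in\mathbf Z/q$ and $t\in\mathbf Z$, the *mark* $(j,t)$ is the point $\zeta_j(t)\in\mathbf C^*$. We call $t$ its *level* and $j+t\in\mathbf Z/q$ its *phase*. If $t\ge1$, its *word* consists of the first $t$ digits of $\theta_j$. The curve $\zeta_j$ passes through this mark with speed $\sigma_{j+t}$. Multiplication by $\lambda$ preserves the phase and lowers the level by one.

Two indices $j,j'$ are *distant* if the positions of $\theta_j$ and $\theta_{j'}$ are at cyclic distance greater than $u$. This relation is preserved when both indices are shifted by the same amount. If two angles with distant indices begin with the same word, that word has weight greater than $u$.

*Step 1: Choice of a level.* For each word $a$ of length $t\ge m$, choose a mark $(j,t)$ with this word and put $\omega_a=\omega_j(t)$. Every other mark $(k,t)$ with this word has $|\omega_k(t)-\omega_a|\le2^{-t}$. Let $V_a\subset W_a$ be the disks about $\omega_a$ of radii $2\cdot2^{-t}$ and $5\cdot 2^{-t}$. The map $E$ is univalent on $W_a$. Different words of the same length correspond to different dyadic intervals. Hence *no point lies in more than $C$ of the sets $E(W_a)$.*

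These sets lie in a disk $|z|<R$ with $R\le C$, and we can choose $R$ so that the circle $|z|=R$ is at distance at least $1$ from $P$. Let $\rho_X$ be the hyperbolic density of $X$. On that circle $|\nabla\log\rho_X|\le4$, by Bieberbach's inequality applied to a local inverse of the universal covering. The circle encloses at most $Cq$ punctures. By Gauss–Bonnet, $X\cap\{|z|<R\}$ has hyperbolic area at most $Cq$.

Call $a$ *bad* if $E(W_a)$ meets $P$ or has hyperbolic area at least $\eta/(N\log q)^2$, and *good* otherwise. Here $\eta>0$ is a small absolute constant, fixed in Step 2. There are at most $CqN^2\log^2q$ bad words, and by Lemma 1 each has weight at most $5q/r$. So there is a level $\ell$ with $m\le\ell<2m$ at which the bad words have total weight at most
$$
\frac{Cq^2N^2\log^2q}{rm}\le C\,\frac qu\,\log^2q. \tag{4}
$$
Fix this $\ell$. Each phase has exactly one mark of level $\ell$, and we call the phase good or bad according to the word of that mark. Thus (4) bounds the number of bad phases.

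Now fix $s\ge q^{-3}$, and let $\mathcal F_s$ be the set of good phases with $s\le\sigma_\phi<2s$. Assume that it is nonempty. A *crowded pair* is an ordered pair of marks whose phases are in $\mathcal F_s$, whose indices are distant, and which are at most $4Ns$ apart in $\mathbf C^*$. Let $\mathcal P$ be the number of crowded pairs modulo multiplication by $\lambda$. In Steps 2 and 3 we prove
$$
\mathcal P\le CN^2q/u. \tag{5}
$$
At the cost of a factor $2$, it is enough to count crowded pairs of the form $(j,\ell),(j',t')$ with $t'\ge\ell$.

*Step 2: Crowded pairs have few types.* For each good word $a$ of length $\ell$, fix a universal covering $\mathbf D\to X$ which sends $0$ to $E(\omega_a)$. Let $\widetilde E:W_a\to\mathbf D$ be the lift of $E$ with $\widetilde E(\omega_a)=0$. It is univalent. Put $h=2^{-\ell}|\widetilde E'(\omega_a)|$. Since $a$ is good,
$$
h\le\frac{C\sqrt\eta}{N\log q}, \tag{6}
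$$
with $C$ independent of $\eta$.

Consider a crowded pair $(j,\ell),(j',t')$ with words $a,a'$. By the Koebe theorem, $|\widetilde E(\omega_j(\ell))|\le Ch$, and the hyperbolic speed of $R_j$ at $\ell$ is $\asymp h$. Put $\zeta=\zeta_j(\ell)$. Since $\psi:Y\to X$ is a local isometry,
$$
s\,|\zeta|\,\rho_Y(\zeta)\asymp h. \tag{7}
$$

Let $\Delta\subset\mathbf C^*$ be the flat disk of radius $10Ns$ about $\zeta$. We claim that $\Delta\subset Y$. Suppose that $\xi\in\Delta-Y$. The complement of $Y$ is forward invariant under multiplication by $\lambda$, so it contains a point $\xi'$ with $2|\xi|\le|\xi'|\le4|\xi|$. Compare $Y$ with $\mathbf C-\{\xi,\xi'\}$, and recall that the hyperbolic density of $\mathbf C-\{0,1\}$ near $0$ is $\asymp 1/(|z|\log(1/|z|))$. We get
$$
|\zeta|\,\rho_Y(\zeta)\ge\frac1{CNs\log(1/(Ns))}\ge\frac1{CNs\log q}.
$$
For a sufficiently small absolute constant $\eta$ this contradicts (6) and (7). This fixes $\eta$ and proves the claim.

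Let $F:\Delta\to\mathbf D$ be the lift of $\psi$ with $F(\zeta)=\widetilde E(\omega_j(\ell))$. The covering $\mathbf D\to X$ factors through a covering $\mathbf D\to Y$ of which $F$ is a section. So $F$ is univalent. By (7) and the Koebe theorem, on the concentric disk of radius $5Ns$ we have
$$
|F'|\asymp h/s,\qquad|F|\le CNh,
$$
where the derivative is taken in the flat coordinate.

The disk $V_{a'}$ is contained in $\omega_{j'}(\{|\tau-t'|<0.6\})$. By the Koebe theorem again, $\zeta_{j'}\circ\omega_{j'}^{-1}$ maps it onto a set of flat diameter at most $Cs$ and flat area at least $s^2/C$. This set contains the mark $(j',t')$, so it lies within $5Ns$ of $\zeta$. Consequently
$$
G=F\circ\zeta_{j'}\circ\omega_{j'}^{-1}:V_{a'}\to\mathbf D
$$
is a lift of $E|V_{a'}$. Its image has Euclidean area at least $h^2/C$ and lies in $\{|z|\le CNh\}$.

Define the *type* of the crowded pair to be the triple $(a,a',G)$. Different lifts of $E|V_{a'}$ have disjoint images, and the sets $E(V_{a'})$ have bounded overlap. Comparing areas, we see that *each word $a$ is the first entry of at most $CN^2$ types.*

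*Step 3: Each type has few crowded pairs.* For $j,k\in\mathbf Z/q$, let $n(j,k)$ be the least $n\ge1$ with $\epsilon_{j-n}\ne\epsilon_{k-n}$. It is infinite only when $j=k$. Fix a type $(a,a',G)$. A crowded pair of this type is determined by its two indices. Let $\mathcal S$ be the set of pairs of indices which occur.

We first show that
$$
n(j,k)=n(j',k')\qquad\text{for all }(j,j'),(k,k')\in\mathcal S. \tag{8}
$$
Let $I_j$ be the flat segment from $\zeta_j(\ell)$ to $\zeta_{j'}(t')$, and put $\gamma_j=\psi(I_j)$. Define $I_k$ and $\gamma_k$ in the same way. Let $\beta$ and $\beta'$ be the images under $E$ of the vertical segments $[\omega_j(\ell),\omega_k(\ell)]$ and $[\omega_{j'}(t'),\omega_{k'}(t')]$. Because the two pairs have the same type, the paths $\gamma_j\beta'$ and $\beta\gamma_k$ have lifts to $\mathbf D$ with common endpoints. So they are homotopic in $X$, and their lifts under $f^n$ starting at $R_{j-n}(\ell+n)$ end at the same point.

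The lift of $\gamma_j$ is $\psi(\lambda^{-n}I_j)$, which ends at $R_{j'-n}(t'+n)$. The lift of $\beta'$ which follows it ends at $E(10\cdot2^{-t'-n}+i\vartheta)$, where
$$
\vartheta=0.\epsilon_{j'-n}\dots\epsilon_{j'-1}\epsilon_{k'}\epsilon_{k'+1}\dots
$$
If $n<n(j,k)$, then the lift of $\beta$ ends at $R_{k-n}(\ell+n)$, and the lift of $\gamma_k$ which follows it ends at $R_{k'-n}(t'+n)$. So $\vartheta=\theta_{k'-n}$, which says that $n<n(j',k')$. Reversing $\gamma_j$ and $\gamma_k$ gives the converse, and (8) follows.

Next we show that
$$
|\mathcal S|\le1+2\,\mathrm{wt}(a)/u. \tag{9}
$$
We may assume that $|\mathcal S|\ge2$. Take distinct members $(j,j')$ and $(k,k')$. By (8), the number $n=n(j,k)=n(j',k')$ is finite, and both words
$$
\epsilon_{j-n+1}\dots\epsilon_{j-1}\,a\qquad\text{and}\qquad\epsilon_{j'-n+1}\dots\epsilon_{j'-1}\,a'
$$
are special. By Lemma 1 the first is a prefix of the second. Hence $a$ is a prefix of $a'$, and
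$$
n(j,k)\le n(j,j'). \tag{10}
$$

For $(j,j')\in\mathcal S$ put $\nu=n(j,j')$, and let $B(j,j')$ be the set of $i$ such that $\theta_i$ begins with $a$ and $n(i,j)\ge\nu$. Its cardinality is the weight of the word $\epsilon_{j-\nu+1}\dots\epsilon_{j-1}a$. The angles with the distant indices $j-\nu+1$ and $j'-\nu+1$ both begin with this word. So $|B(j,j')|>u$.

Suppose that $B(j,j')$ meets $B(k,k')$ for two distinct members, ordered so that $\nu=n(j,j')\le n(k,k')$. Then $n(j,k)\ge\nu$. By (10) and (8),
$$
n(j,k)=n(j',k')=n(j,j')=\nu .
$$
As there are only two digits, it follows that $\epsilon_{k-\nu}\ne\epsilon_{k'-\nu}$. So $n(k,k')=\nu$ as well.

Thus all the members $(j,j')$ whose sets $B(j,j')$ contain a given index have the same $\nu$, and they have pairwise different digits $\epsilon_{j-\nu}$. There are at most two of them. Therefore $u|\mathcal S|\le2\,\mathrm{wt}(a)$, which proves (9).

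There are at most $\ell+1\le Cq/u$ words of length $\ell$, and their weights add up to $q$. Summing (9) over all types gives (5).

*Step 4: An economical covering of $\Gamma$.* Let $\Gamma_\phi$ be the image of $\zeta_0([\phi,\phi+1])$ in $T'$. These $q$ arcs cover $\Gamma$.

If $Ns>|\Omega|$ for some nonempty $\mathcal F_s$, then (3) and (2) give $|\Omega|^2\le CN^2A\le CN^2|\Omega|/q$. So $|\Omega|\le Cu^4/q\le C/u$, and we are done. We may therefore assume that $Ns\le|\Omega|$ whenever $\mathcal F_s$ is nonempty.

Fix such an $s$. For $\xi\in\mathbf C^*$, let $n_j(\xi)$ be the number of marks with index $j$ and phase in $\mathcal F_s$ which lie within $2Ns$ of $\xi$. The function
$$
x(\xi)=\sum_j\min(n_j(\xi),N)
$$
is invariant under multiplication by $\lambda$, so it is a function on $T$. Separating distant pairs of indices from the others, we have
$$
x^2\le(2u+1)N\sum_jn_j+\sum_{j,j'\ \mathrm{distant}}n_jn_{j'} .
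$$
Integrating and using (5),
$$
\int_Tx^2\le C(Ns)^2(uNq+\mathcal P)\le C(Ns)^2N^2q/u. \tag{11}
$$

Among the initial points of the arcs $\Gamma_\phi$ with $\phi\in\mathcal F_s$, choose a maximal $Ns$-separated subset $\{\xi_i\}$ in $T'$. Let $k_i$ be the number of these initial points within $Ns$ of $\xi_i$. The corresponding $k_i$ arcs can be covered one at a time, or all together by one disk of diameter $CNs$. So they can be covered with total diameter at most $Cs\min(k_i,N)$.

The open disks of radius $Ns/2$ about the $\xi_i$ are embedded in $T'$ and disjoint, and $n_0\ge k_i$ on the $i$-th disk. Also $\int_{T'}\min(n_0,N)=\int_Tx$. Hence all the arcs with phase in $\mathcal F_s$ can be covered with total diameter at most
$$
\frac{Cs}{(Ns)^2}\int_Tx\le\frac{Cs}{(Ns)^2}\Big(A\int_Tx^2\Big)^{1/2}\le C\sqrt{Aq/u},
$$
by (11).

The good phases with $\sigma_\phi\ge q^{-3}$ fall into at most $C\log q$ sets $\mathcal F_s$. By (3), (4) and Cauchy–Schwarz, the arcs with bad phase have total diameter at most $C\log q\,\sqrt{Aq/u}$. The arcs with $\sigma_\phi<q^{-3}$ contribute at most $Cq^{-2}$. Now $(*)$ and (2) give
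$$
|\Omega|\le C\log q\,\sqrt{|\Omega|/u}+Cq^{-2}.
$$
Therefore $|\Omega|\le C\log^2q/u$. ∎

**2.3 Fractions close to a fraction of small denominator.** Proposition 1 says little when $p/q$ is very close to a fraction with small denominator. In that case we use the hyperbolic component attached there. The first-order expansion in the next proof is due to Guckenheimer and McGehee [GMc].

**Lemma 2.** *If $\lambda=\exp(2\pi ir'/r+\xi)$ and $Q(z)=\lambda z+z^2$ has no attracting cycle in $\mathbf C$, then $\operatorname{Re}\xi\le Cr^4|\xi|^2$.*

**Proof.** We may assume that $0<|\xi|\le r^{-4}/2$, since the inequality is trivial otherwise. We now let $\xi$ vary.

At $\xi=0$ the origin is a fixed point of $Q^{\circ r}$ of multiplicity exactly $r+1$, because $Q$ has only one finite critical point. For small $\xi\neq0$ it splits into the origin and a cycle of period $r$. By Theorem 1, the multiplier $\mu(\xi)$ of this cycle extends holomorphically to $|\xi|<2\pi/r^3$, and equals $1$ only at $\xi=0$. The sum of holomorphic indices
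$$
\frac1{1-e^{r\xi}}+\frac r{1-\mu(\xi)}
$$
stays bounded as $\xi\to0$. So $1-\mu(\xi)\sim r^2\xi$.

Hence $g=\log\big((1-\mu)/(r^2\xi)\big)$ is holomorphic on this disk, with $g(0)=0$. For $|\xi|\le r^{-3}$ the periodic points of $Q$ are uniformly bounded, so $|\mu|\le C^r$. By the maximum principle, $\operatorname{Re}g\le Cr$ there. The Borel–Carathéodory inequality gives $|g|\le Cr^4|\xi|$ for $|\xi|\le r^{-3}/2$. For $|\xi|\le r^{-4}/2$ we thus have
$$
\Big|\frac{r^2}{1-\mu}-\frac1\xi\Big|\le Cr^4 .
$$
If $|\mu|\ge1$, then $\operatorname{Re}\frac1{1-\mu}\le\frac12$. So $\operatorname{Re}(1/\xi)\le Cr^4$, as required. ∎

**Proposition 2.** *Every test parameter for $p/q$ satisfies $|L|\le Cq^{-25/24}\log^2q$.*

**Proof.** Let $\kappa>0$ be a small absolute constant, to be chosen below. By (2) we may assume that $q$ is large. Put $u=\lfloor(\kappa q^{1/4})^{1/6}\rfloor$ and $m=\lfloor q/u\rfloor$. By Dirichlet's theorem there is a fraction $r'/r$ with $r\le m$ and $|p/q-r'/r|\le1/(rm)$.

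If $r\ge\kappa q^{1/4}$, Proposition 1 applies and gives the result.

Suppose that $r<\kappa q^{1/4}$. The map $f$ is conjugate to $\lambda z+z^2$, and it has no attracting cycle in $\mathbf C$ because its critical point escapes. Apply Lemma 2 with $\xi=L+2\pi i(p/q-r'/r)$. By (2) we have $|L|^2\le\pi\operatorname{Re}L/q=\pi\operatorname{Re}\xi/q$. Therefore
$$
|L|\le\frac{Cr^2}{\sqrt q}\Big(|L|+\frac{2\pi}{rm}\Big).
$$
Choose $\kappa$ so that $C\kappa^2\le1/2$ for this $C$. Then $|L|\le Cr/(m\sqrt q)\le Cq^{-29/24}$. ∎

**2.4 From test parameters to the limb.**

**Lemma 3.** *Suppose that $|L|\le\varepsilon$ for every test parameter of $p/q$. Suppose also that the same bound holds, with $p'/q'$ in place of $p/q$, for every neighbor $p'/q'$ with $q'\ge q$. Then $|\lambda-e^{2\pi ip/q}|\le C(\varepsilon+q^{-2})$ on $M_{p/q}$.*

**Proof.** The function $\lambda(\omega)=1-\sqrt{1-4c(\omega)}$ continues holomorphically from $0<\operatorname{Im}\omega<1$ to the right half-plane. It omits the closed unit disk, and it is univalent on every disk of radius at most $1/2$. By the Koebe theorem,
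$$
|\lambda'(\omega)|\operatorname{Re}\omega\le4(|\lambda(\omega)|-1)\qquad\text{for }\operatorname{Re}\omega\le1/2 .
$$
Integrating along a vertical segment gives
$$
|\lambda(\omega)-\lambda(\omega')|\le C(|\lambda(\omega')|-1) \tag{12}
$$
whenever $\operatorname{Re}\omega=\operatorname{Re}\omega'=y\le1/2$ and $|\omega-\omega'|\le9y$.

Put $y_0=2^{-q-1}$. The limb is enclosed by the Jordan curve made of the arc $c(y_0+i[\theta_-,\theta_+])$, the two ray segments $c((0,y_0]+i\theta_\pm)$, and their common landing point. By the maximum principle it is enough to estimate $\lambda$ on this curve.

Since $2y_0\le\theta_+-\theta_-\le4y_0$, on the arc we can use (12) with the test parameter given by $\omega'=y_0+i(\theta_-+y_0)$.

Now let $\omega=y+i\theta_-$, where $y=2^{-t}$ and $t\ge q+1$ is real. If $t\le3q$, use the test parameter given by $\omega'=y+i(\theta_-+y)$.

Suppose that $t>3q$. The denominators of the neighbors $p'/q'<p/q$ are the positive integers in one residue class modulo $q$. So we can choose such a neighbor with $t-q-1\le q'\le t-1$. Then $q'\ge2q$ and $q'+1\le t\le3q'$. Hence $\omega'=y+i(\theta_+(p'/q')-y)$ gives a test parameter for $p'/q'$. By (1),
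$$
|\omega-\omega'|\le y+2^{2-q-q'}\le9y .
$$
By (12), $\lambda(\omega)$ is within $C\varepsilon$ of $e^{2\pi ip'/q'}$, and this point is within $2\pi/q^2$ of $e^{2\pi ip/q}$.

The ray $\theta_+$ is treated in the same way, using neighbors on the right. ∎

Proposition 2 shows that the hypothesis of Lemma 3 holds with $\varepsilon=Cq^{-25/24}\log^2q$. This gives the first assertion of Theorem A. The second follows because $c=\lambda/2-\lambda^2/4$. ∎

## 3. An example.

Consider the Fibonacci ratios $p/q=1/3,\ 2/5,\ 3/8,\ 5/13,\dots$, which are as far as possible from the near-parabolic families of [K].

For $2/5$ we have $\Theta=\{5,9,10,18,20\}/31$ and $\theta_-=0.\overline{01001}$. The words of length two are $00$, $01$ and $10$, with weights $1$, $2$ and $2$. The special words are $0$, $01$ and $010$. They are nested, and this is the property which forces the bundles of rays to split one at a time in Step 3.

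For large $q$ in this sequence, good approximations $r'/r$ exist at every scale. So 2.3 is not needed, and the method gives a better exponent. Take $u=\lfloor(q/2)^{1/7}\rfloor$, and let $r'/r$ be an earlier member of the sequence with $u^6\le r\le2u^6$. Then $r\le q/u$ and $|p/q-r'/r|\le1/r^2$.

Every neighbor $p'/q'$ with $q'\ge q$ satisfies $|p'/q'-r'/r|\le2/r^2$. So Proposition 1 applies to $p/q$ and to all these neighbors, with the same $r$ and $u$. By Lemma 3, the Fibonacci limbs satisfy
$$
\operatorname{diam}M_{p/q}\le C\,\frac{\log^2q}{q^{8/7}} .
$$
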